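\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\e}{\mathrm{e}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title{The variance of the primes exceeds half of its conjectured size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
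We prove unconditionally that there is an absolute constant $c>0$ such that
$$\int_X^{2X}\big(\psi(x+h)-\psi(x)-h\big)^2\de x\ \ge\ hX\Big(\frac12\log\frac{X}{h^3}+c\log X\Big)$$
for large $X$ and $1\le h\le X^{1/1000}$. We prove the analogue for progressions to any one modulus $X^{999/1000}\le q\le X$. On the Riemann Hypothesis we obtain $F(\alpha)\ge\frac32-\alpha+c$ for Montgomery's pair correlation function when $1\le\alpha\le1.001$. This improves the bound of Goldston, Gonek, \"Ozl\"uk and Snyder. Even on the Generalized Riemann Hypothesis, the known lower bounds did not exceed half of the conjectured values.
\end{abstract}

\section{Introduction}
\subsection{Main results}

We consider three related second moments: Montgomery's function $F(\alpha)$ for $\alpha>1$, the variance of the primes in short intervals, and their variance in the progressions to one large modulus. Each has a conjectured asymptotic formula. For intervals whose length is a small power of $X$, and in the corresponding ranges of the other two problems, the best lower bounds stop at one half of the conjecture, even on the Generalized Riemann Hypothesis (GRH). Can one go beyond one half?

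This question was studied by Juhas and by Walker (see \cite[\S1]{walker}), who needed hypotheses on primes in progressions far stronger than GRH. We show that the answer is yes, with no such hypothesis (Corollary \ref{cor}). All three results come from one approximation to the von Mangoldt function, described in Theorem \ref{main}. We begin with the zeros and then turn to the primes.

\subsection{The case of zeros}

Assume the Riemann Hypothesis (RH), let $\gamma,\gamma'$ run over the ordinates of the zeros of $\zeta$, and put
$$F(\alpha):=\frac{2\pi}{T\log T}\sum_{0<\gamma,\gamma'\le T}T^{\ii\alpha(\gamma-\gamma')}\frac{4}{4+(\gamma-\gamma')^2}.$$
Montgomery \cite{montgomery} showed that $F(\alpha)\sim\alpha$ for fixed $0<\alpha<1$, and conjectured that $F(\alpha)\sim1$ for $\alpha\ge1$. The best pointwise lower bound known for $\alpha>1$ is the following.

\begin{theorem}[Goldston, Gonek, \"Ozl\"uk and Snyder \cite{ggos}]\label{ggos}
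Assume GRH and fix $\eps>0$. For large $T$ and $1\le\alpha\le\frac32-\eps$, we have $F(\alpha)\ge\frac32-\alpha-\eps$.
\end{theorem}

Walker \cite{walker} obtained $F(\alpha)\ge\frac{127-100\alpha}{53}-\eps$ for $1\le\alpha<\frac{95}{94}-\eps$. He assumed that the error term in the prime number theorem is $O(x^{1/2+\eps}q^{-1/2})$ for every progression of modulus $q<x^{27/53}$, which is not known even on average over $q$. We improve Theorem \ref{ggos} using RH alone.

\begin{theorem}\label{zeros}
Assume RH. There is an absolute constant $c>0$ such that, for large $T$ and $1\le\alpha\le1.001$,
$$F(\alpha)\ge\frac32-\alpha+c.$$
\end{theorem}

\begin{remark}
A proof of GRH has recently been announced by Alp\"oge \cite{alpoge}. We do not use it. It would remove the hypotheses from Theorems \ref{ggos} and \ref{zeros}, and would leave the bounds themselves unchanged.
\end{remark}

\subsection{The case of primes}

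Put
$$V(X,h):=\int_X^{2X}\big(\psi(x+h)-\psi(x)-h\big)^2\de x,\qquad
V^*(X,q):=\sum_{\substack{a\bmod q\\(a,q)=1}}\Big(\psi(X;q,a)-\frac{X}{\phi(q)}\Big)^2.$$
One expects $V(X,h)\sim hX\log(X/h)$ for $1\le h\le X^{1-\eps}$. By work of Goldston and Montgomery \cite{gm}, this is equivalent on RH to Montgomery's conjecture. Refining Goldston \cite{goldston}, Goldston and Y\i ld\i r\i m \cite{gy} proved on GRH that
$$V(X,h)\ge\Big(\frac12-o(1)\Big)hX\log\frac{X}{h^3}\qquad(1\le h\le X^{1/3-\eps}).$$
Walker \cite{walker} improved this for small $h$ under the conjecture quoted above. Our improvement is unconditional.

\begin{theorem}\label{intervals}
There is an absolute constant $c>0$ such that, for large $X$ and $1\le h\le X^{1/1000}$,
$$V(X,h)\ge hX\Big(\frac12\log\frac{X}{h^3}+c\log X\Big).$$
\end{theorem}

For large moduli, Hooley \cite{hooley} conjectured that $V^*(X,q)\sim X\log q$. Friedlander and Goldston \cite{fg1} proved the lower bound $(\frac12-o(1))X\log q$ for $X(\log X)^{-A}\le q\le X$. On GRH they reached $q\ge X^{2/3+\eps}$, with a constant that does not exceed $\frac12$ (see \cite{fg1,fg2}). The constant $1$ is known on average over $q$, by work of Harper and Soundararajan \cite{hs} when $q=X^{1-o(1)}$. The next result holds for every modulus in its range.

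\begin{theorem}\label{progressions}
There is an absolute constant $c>0$ such that, for large $X$ and every integer $X^{999/1000}\le q\le X$,
$$V^*(X,q)\ge X\Big(\frac12\log\frac{q^3}{X^2}+c\log X\Big).$$
\end{theorem}

Together, these theorems answer the question above.

\begin{corollary}\label{cor}
There is an absolute constant $\delta>0$ such that, for large $X$, $1\le h\le X^\delta$ and $X^{1-\delta}\le q\le X$,
$$V(X,h)\ge\big(\tfrac12+\delta\big)hX\log X\qquad\text{and}\qquad V^*(X,q)\ge\big(\tfrac12+\delta\big)X\log X.$$
On RH, we also have $F(\alpha)\ge\frac12+\delta$ for large $T$ and $1\le\alpha\le1+\delta$.
\end{corollary}

\begin{remark}
The constants $c$ and $\delta$ are computable but extremely small, and Walker's conditional bounds remain numerically stronger. We have not optimized these constants or the exponent $1/1000$.
\end{remark}

\subsection{Notation}

We write $L:=\log X$, $\e(x):=\e^{2\pi\ii x}$ and $\widehat w(y):=\int w(x)\e(-xy)\de x$. The divisor function is $\tau$, the Ramanujan sum is $c_r$, and $\sum^*$ denotes a sum over primitive characters. We set
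$$E(x;d,a):=\psi(x;d,a)-\Ind_{(a,d)=1}\frac{x}{\phi(d)},\qquad \Lambda_y(n):=\sum_{d\mid n}\mu(d)\log^+\frac yd.$$

The letter $B\ge1$ denotes a fixed number. A \emph{kernel} is a smooth function $\Phi(u,y)$ on $[0,B]\times\R$ such that $\Phi$ and all its partial derivatives decay faster than any power of $|y|$, and
$$\int_\R\Phi(u,y)\de y=0\quad\text{for every }u.$$

The letter $\eta$ denotes a sufficiently small absolute constant. We write $f\lesssim g$ if $f\ll X^{C\eta}g$ for some absolute $C$ independent of $\eta$. This notation absorbs logarithms and divisor functions. Implied constants may depend on $\eta$, $B$ and the fixed smooth functions in use, but never on $h$, $q$ or a residue class. Estimates involving a Schwartz function $K$ are uniform on bounded subsets of the Schwartz space.

\subsection{Outline of the proofs}

As in \cite{goldston,fg1,ggos}, we bound a second moment from below by $\|f\|^2\ge2\operatorname{Re}\langle f,g\rangle-\|g\|^2$, where $g$ is built from a divisor sum that imitates $\Lambda$. In intervals of length $h$, each major arc with denominator $r>h$ contributes to the variance. The denominators up to $D$ contribute $hX\log(D/h)$ in total. To use them, one must count primes to moduli up to $D$ with a relative error of about $1/h$, on average over $h$ residue classes. GRH allows $D=(X/h)^{1/2}$, and this is the source of the term $\frac12\log(X/h^3)$.

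Since we only want a lower bound, we may choose which larger denominators to add. Any set of positive logarithmic density gains a multiple of $\log X$. We take the numbers $d_0P$, where $d_0\le X^\eta$ and $P>X^{1/2}$ is a product of $200$ primes of nearly equal size. The factor $d_0$ supplies the density. The factor $P$ can be split almost anywhere and has no small divisor other than $1$, so the dispersion method gives a power saving. The outcome is the following statement, in which only the diagonal terms $k=0$ matter.

\begin{theorem}\label{main}
There is an absolute constant $\eps>0$ with the following property. Let $X$ be large and $1\le h\le X^{1/1000}$. Then there are a number $\sigma$ with
\begin{equation}\label{sigma}
\frac12\log\frac X{h^3}+\eps L\le\sigma\le L
\end{equation}
and a function $\nu(n)=\sum_{d\mid n}\lambda_d$ on $\Z$, with real coefficients $\lambda_d\ll L$ supported on $d\le X^{2/3}$, such that the following hold.
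\begin{enumerate}
\item[(i)] We have $\nu(p)=\sigma$ for all primes $p>X^{1/2}$. For real $W\in C_c^\infty(0,\infty)$, we have
$$\sum_n\nu(n)^2W(n/X)^2\le\sigma X\int W^2+O(X).$$
\item[(ii)] For every kernel $\Phi$ and every integer $1\le q\le X/h$,
$$\sum_{k\ne0}\sum_{1\le n\le BX}\Lambda(n)\nu(n+kq)\,\Phi\Big(\frac nX,\frac kh\Big)\ll X.$$
\item[(iii)] The bound in (ii) also holds with $\nu(n)$ in place of $\Lambda(n)$ in two cases: when $q=1$ and $\Phi$ vanishes for $u$ near $0$ and $B$; and when $q=X/h$ and the kernel is $W(u)W(u+y)$ with $W\in C_c^\infty(0,B)$.
\end{enumerate}
\end{theorem}

Our deepest input is the following refinement of work of Duke, Friedlander and Iwaniec \cite{dfi}. Here $\|\cdot\|$ is the $\ell^2$ norm and $\delta>0$ is arbitrary.

\begin{theorem}[{Bettin and Chandee \cite[Theorem 1 and Corollary 1]{bc}}]\label{bc}
Let the sequences $(x_u)$ and $(y_v)$ be supported on $[D_1/2,D_1]$ and $[D_2/2,D_2]$.
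\begin{enumerate}
\item[(a)] For every integer $\vartheta\ne0$,
$$\sum_{(u,v)=1}x_uy_v\,\e\Big(\frac{\vartheta\overline u}{v}\Big)\ll\|x\|\|y\|\Big(1+\frac{|\vartheta|}{D_1D_2}\Big)^{\frac12}\Big((D_1D_2)^{\frac7{20}+\delta}(D_1+D_2)^{\frac14}+(D_1D_2)^{\frac38+\delta}(D_1+D_2)^{\frac18}\Big).$$
\item[(b)] Let $f_i$ be supported on $[M_i/2,M_i]$, with $f_i^{(j)}\ll_j(\Theta/M_i)^j$ for all $j\ge0$ and some $\Theta>1$. If $D_1M_1\asymp D_2M_2$, then for every integer $a\ne0$,
\begin{multline*}
\sum_{vm_2-um_1=a}x_uy_vf_1(m_1)f_2(m_2)=\sum_{(u,v)\mid a}\frac{x_uy_v}{[u,v]}\int f_1\Big(\frac tu\Big)f_2\Big(\frac{t+a}v\Big)\de t\\
+O\Big(\Theta^{\frac32}\|x\|\|y\|(D_1D_2)^{\frac7{20}}(D_1+D_2)^{\frac14+\delta}(M_1M_2)^\delta\Big).
\end{multline*}
\end{enumerate}
\end{theorem}

Several steps follow earlier work. Harper and Soundararajan \cite{hs} used $\Lambda_y$ and Graham's theorem for variance bounds. Bazin \cite{bazin} obtained unconditional lower bounds for prime exponential sums in intervals of power length, by treating the major arcs with a Bombieri--Vinogradov type estimate. Proposition \ref{small} plays that role here. Dispersion for factorable moduli is due to Fouvry and Iwaniec \cite{fi} and Bombieri, Friedlander and Iwaniec \cite{bfi}; see also Zhang \cite{zhang}. Drappeau \cite{drappeau} obtained power savings from dispersion by setting small conductors aside, and Fouvry and Radziwi\l\l\ \cite{fr} combined it with Theorem \ref{bc}. Drappeau, Pratt and Radziwi\l\l\ \cite{dpr} used dispersion to pass the GRH range for the one-level density of Dirichlet $L$-functions. Finally, Walker \cite{walker} used Theorem \ref{bc} for correlations like those in (iii).

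\section{A divisor sum of level beyond $X^{1/2}$}

\subsection{Construction and main terms}

Put $J:=200$ and $Y:=X^{1/400}$, so that $Y^J=X^{1/2}$. For $1\le i\le J$, let $\cI_i$ be the set of primes in $(YX^{(i-1)\eta},YX^{i\eta}]$, and let
$$\omega_i(n):=\#\{p\in\cI_i:p\mid n\},\qquad\kappa_i:=\sum_{p\in\cI_i}\frac1p,\qquad\kappa:=\prod_{i\le J}\kappa_i.$$
By Mertens' theorem each $\kappa_i$ tends to a limit in $(0,1)$, so $\kappa$ tends to a limit $\kappa_\infty>0$. For $I\subseteq\{1,\dots,J\}$, let $\cP_I$ be the set of products $\prod_{i\in I}p_i$ with $p_i\in\cI_i$. Write $\cP:=\cP_{\{1,\dots,J\}}$. Every $P\in\cP_I$ satisfies $Y^{|I|}\le P\lesssim Y^{|I|}$.

With $C_0:=800^{2J}$, we set
$$\eps:=\frac{\eta\kappa_\infty^2}{4C_0},\qquad z:=X^\eta,\qquad H:=hX^\eps,\qquad D:=(X/h)^{1/2}X^{-\eps},$$
and define
\begin{equation}\label{def-nu}
\nu:=\Lambda_D-\Lambda_H+\frac{\kappa}{C_0}\nu_1,\qquad\nu_1(n):=\Lambda_z(n)\prod_{i\le J}\big(\kappa_i-\omega_i(n)\big),\qquad\sigma:=\log\frac DH+\frac{\kappa^2}{C_0}\log z.
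\end{equation}
Then (\ref{sigma}) holds for large $X$, and $\nu(p)=\sigma$ for primes $p>X^{1/2}$. Expanding the product gives
\begin{equation}\label{expand}
\nu_1(n)=\sum_I(-1)^{|I|}\Big(\prod_{i\notin I}\kappa_i\Big)\sum_{P\in\cP_I}\sum_{d_0\le z}\mu(d_0)\log\frac z{d_0}\,\Ind_{d_0P\mid n}.
\end{equation}
Hence $\nu(n)=\sum_{d\mid n}\lambda_d$, where $\lambda_d\ll L$ is supported on squarefree $d\lesssim X^{1/2}$.

To bound the mean square of $\nu$, we use the following result.

\begin{lemma}[Graham \cite{graham}]\label{graham}
For $1\le y_1\le y_2\le N$, we have $\sum_{n\le N}\Lambda_{y_1}(n)\Lambda_{y_2}(n)=N\log y_1+O(N)$.
\end{lemma}

\begin{lemma}\label{diagonal}
For real $W\in C_c^\infty(0,\infty)$, we have $\sum_n\nu(n)^2W(n/X)^2\le\sigma X\int W^2+O(X)$.
\end{lemma}

\begin{proof}
Let $N\asymp X$. Lemma \ref{graham} gives
$$\sum_{n\le N}(\Lambda_D-\Lambda_H)(n)^2=N\log\frac DH+O(N),\qquad\sum_{n\le N}\Lambda_z(n)^2=N\log z+O(N).$$
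For $1\le n\le X^2$ we have $\omega_i(n)\le800$, so $\nu_1(n)^2\le C_0\Lambda_z(n)^2$. By partial summation, it remains to show that
\begin{equation}\label{orth}
\sum_{n\le N}\Lambda_y(n)\nu_1(n)\ll N\qquad(y\le X^{1/2}).
\end{equation}

For $M\ge X^{1/3}$ and $0<y'\le X$, we have
$$\sum_{m\le M}\Lambda_{y'}(m)\Lambda_z(m)=M\log^+\min(y',z)+O(M).$$
This is trivial for $y'<1$ and is Lemma \ref{graham} for $1\le y'\le M$. For $y'>M$ it holds because $\Lambda_{y'}(m)=\Lambda_M(m)$ when $1<m\le M$.

Let $P\in\cP_I$. Then $\Lambda_z(Pm)=\Lambda_z(m)$, and $\Lambda_y(Pm)=\sum_{e\mid P}\mu(e)\Lambda_{y/e}(m)$ if $(m,P)=1$. Only $O(N/PY)$ integers $m\le N/P$ fail this condition. With $G(e):=\log^+\min(y/e,z)$, we therefore get
\begin{align*}
\sum_{n\le N}\Lambda_y(n)\Lambda_z(n)\prod_{i\in I}\omega_i(n)&=N\sum_{P\in\cP_I}\frac1P\sum_{e\mid P}\mu(e)G(e)+O(N)\\
&=N\sum_{I'\subseteq I}(-1)^{|I'|}\Big(\prod_{i\in I\setminus I'}\kappa_i\Big)\sum_{e\in\cP_{I'}}\frac{G(e)}e+O(N).
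\end{align*}
Multiply by $(-1)^{|I|}\prod_{i\notin I}\kappa_i$ and sum over $I$. The term indexed by $I'$ acquires the factor $\sum_{I\supseteq I'}(-1)^{|I|}$, which vanishes unless $I'=\{1,\dots,J\}$. In that case $e>X^{1/2}\ge y$, so $G(e)=0$. This proves (\ref{orth}).
\end{proof}

The amplitude of $\nu$ at the fractions of denominator $r$ is
$$\widetilde\nu(r):=\sum_{r\mid d}\frac{\lambda_d}d\ll\frac{L^2}r.$$
It is very small unless $r$ is well beyond $h$. This disposes of the main terms off the diagonal.

\begin{lemma}\label{singular}
Let $K$ be a Schwartz function with $\int K=0$. Let $1\le q\le X$ and $g(r)\ll L^2/r$. Then
$$\sum_{k\ne0}K(k/h)\sum_r\widetilde\nu(r)g(r)c_r(kq)\ll1.$$
\end{lemma}

\begin{proof}
Only squarefree $r\le X$ occur. Write $r=r_1r_2$ with $r_1=(r,q)$, so that $c_r(kq)=\phi(r_1)\sum_{e\mid(r_2,k)}e\mu(r_2/e)$. Since $\int K=0$, we have $\sum_{k\ne0}K(k/y)\ll\min(1,y)$ for all $y>0$. Hence
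$$\sum_{k\ne0}K(k/h)c_r(kq)\ll\tau(r)\min\big(r,h(r,q)\big).$$
The terms $r>hX^{\eps/2}$ therefore contribute $\ll L^4X^{-\eps/2}\sum_{r\le X}\tau(r)(r,q)/r\ll1$.

Now let $r\le hX^{\eps/2}$. Then $r<Y$, so the contribution of (\ref{expand}) to $\widetilde\nu(r)$ has the factor $\kappa_1-\sum_{p\in\cI_1}1/p=0$. For $y\in\{D,H\}$ we have $y/r\ge X^{\eps/2}$, and a standard consequence of the prime number theorem \cite[(5.4)]{hs} gives
$$\sum_{r\mid d}\frac{\mu(d)}d\log^+\frac yd=\frac{\mu(r)}{\phi(r)}+O\Big(\frac{\tau(r)}{rL^{10}}\Big).$$
Thus $\widetilde\nu(r)\ll\tau(r)r^{-1}L^{-10}$, and these terms contribute $\ll L^{-8}\sum_{r\le X}\tau(r)^2/r\ll1$.
\end{proof}

\subsection{The setting $d\le D$}

We use the same decomposition of $\Lambda$ here and in the next subsection.

\begin{lemma}\label{vaughan}
Let $x\le BX$ and let $\Gamma$ be an arithmetic function. Then $\sum_{X^{1/10}<n\le x}\Lambda(n)\Gamma(n)$ is a superposition, of total mass $L^{O(1)}$ and independent of $\Gamma$, of sums of the two types
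$$\text{(I)}\quad\sum_{m\le X^{1/5}}\alpha_m\sum_{n\le x_m}\Gamma(mn),\qquad\qquad\text{(II)}\quad\sum_{m\le M}\sum_{N<n\le2N}\alpha_m\beta_n\Gamma(mn).$$
Here $|\alpha_m|\le\tau(m)$, $|\beta_n|\le1$, $x_m\le x/m$, $MN=BX$ and $X^{1/10}\le N\le M$. The sequence $\beta$ is supported either on squarefree numbers or on proper prime powers.
\end{lemma}

\begin{proof}
With $U=X^{1/10}$, Vaughan's identity reads
$$\Lambda_{>U}=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*\Lambda_{>U}*1.$$
The first two terms give sums of type I after partial summation. In the third, split the variables carrying $\mu$ and $\Lambda$ into dyadic ranges. Let $n$ be the one with the lower range, and let $m$ be the product of the other two variables. Perron's formula removes the condition $mn\le x$ at the cost of a factor $O(L)$.
\end{proof}

For $x\le BX$, an integer $q\ge1$ and a Schwartz function $K$ with $\int K=0$, we put
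\begin{equation}\label{def-E}
\cE(d):=\sum_{k\ne0}K(k/h)E(x;d,-kq).
\end{equation}

\begin{prop}\label{small}
For every fixed $A$, we have $\sum_{d\le D}|\cE(d)|\ll XL^{-A}$.
\end{prop}

\begin{proof}
For a primitive character $\chi$ modulo $f$, put
$$\psi'(\chi):=\sum_{n\le x}\Lambda(n)\chi(n)-x\Ind_{f=1},\qquad K_y(\chi):=\sum_{k\ne0}\overline\chi(k)K(k/y).$$
Since $\widehat K(0)=0$, Poisson summation gives, for every $y>0$,
\begin{equation}\label{pv}
K_y(\chi)\ll1+\frac y{\sqrt f}\sum_{b\ne0}\big|\widehat K(by/f)\big|\ll\sqrt f.
\end{equation}
Let $\chi^*$ be the primitive character inducing a character $\chi$ modulo $d$. For every integer $a$,
$$E(x;d,a)=\frac1{\phi(d)}\sum_{\chi\bmod d}\overline\chi(a)\psi'(\chi^*)+O(L^2).$$
Moreover $\sum_{k\ne0}\overline\chi(k)K(k/h)=\sum_{e\mid d}\mu(e)\overline{\chi^*}(e)K_{h/e}(\chi^*)$. Only those $e$ coprime to the conductor $f$ contribute, and then $ef\mid d$. As $\sum_{d\le D,\,ef\mid d}1/\phi(d)\ll L^2/(ef)$, we obtain
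$$\sum_{d\le D}|\cE(d)|\ll DhL^2+L^4\sup_{y\le h}\ \sup_{1\le Q\le D}T(y,Q),\qquad T(y,Q):=\frac1Q\sum_{Q\le f<2Q}\ \sideset{}{^*}\sum_{\chi\bmod f}|K_y(\chi)\psi'(\chi)|.$$

If $Q\le L^{2A+16}$, then (\ref{pv}) and the Siegel--Walfisz theorem suffice. If $L^{2A+16}<Q\le X^{1/4}$, then (\ref{pv}) and Vaughan's mean value theorem \cite[Chapter 28]{davenport} give
$$T(y,Q)\ll Q^{-1/2}\big(X+X^{5/6}Q+X^{1/2}Q^2\big)L^4\ll XL^{-A-4}.$$

Finally let $X^{1/4}<Q\le D$, and apply Lemma \ref{vaughan} with $\Gamma=\chi$. By the P\'olya--Vinogradov inequality and the bound $K_y(\chi)\ll h$, the sums of type I and the terms $n\le X^{1/10}$ contribute $\ll hQ^{3/2}X^{1/5+o(1)}\ll X^{0.96}$.

For a sum of type II, truncate $K_y(\chi)$ at $|k|\le h':=hX^{\eps/4}$ with negligible error, and treat the two signs of $k$ separately. The product of $\overline{K_y(\chi)}$ with $\sum\beta_n\chi(n)$ is then a character sum of length $O(Nh')$ with divisor-bounded coefficients. By Cauchy's inequality and the large sieve, the contribution is
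$$\ll\frac{X^{o(1)}}Q\big((M+Q^2)(Nh'+Q^2)Xh'\big)^{1/2}\ll X^{o(1)}(Xh')^{1/2}\Big(\frac{(Xh')^{1/2}}Q+M^{1/2}+(Nh')^{1/2}+Q\Big).$$
We have $M\ll X^{9/10}$, $N\ll X^{1/2}$ and $X^{1/4}<Q\le(X/h)^{1/2}X^{-\eps}$, so this is $\ll X^{1-\eps/2}$.
\end{proof}

\subsection{The setting $d>X^{1/2}$}

For the remaining moduli we save a power of $X$ in each residue class separately.

\begin{prop}\label{large}
For $x\le BX$, $d\le z$ and $0<|a|\le X^{1+\eta}$, we have
$$\sum_{P\in\cP}E(x;dP,a)-\kappa E(x;d,a)\lesssim XY^{-1/2}=X^{1-1/800}.$$
\end{prop}

Only $O(1)$ primes in the sets $\cI_i$ divide $a$. Deleting them changes the sum over $P$ by $\lesssim X^{1/2}$ and changes $\kappa$ by $O(1/Y)$. In this subsection we therefore assume that none of these primes divides $a$. We put
$$\Gamma(n):=\sum_{P\in\cP}\Big(\Ind_{n\equiv a\,(P)}-\frac1P\Big).$$
The main step is the following bilinear estimate.

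\begin{lemma}\label{bilinear}
Let $M,N,\alpha,\beta$ be as in a sum of type II, with $\beta$ supported on squarefree numbers. Then
$$\cB:=\sum_{m\le M}\sum_{N<n\le2N}\alpha_m\beta_n\Gamma(mn)\lesssim XY^{-1/2}.$$
\end{lemma}

\begin{proof}
\emph{Step 1: factoring the modulus.} Choose the integer $i_0$ such that
$$R:=Y^{i_0},\qquad S:=X^{1/2}/R,\qquad Z:=N/R\qquad\text{satisfy}\qquad Y\le Z<Y^2.$$
Then $1\le i_0\le J-1$. Each $P\in\cP$ factors uniquely as $rs$, with $r\in\cR:=\cP_{\{1,\dots,i_0\}}$ and $s\in\cS:=\cP_{\{i_0+1,\dots,J\}}$. We have $\cR\subset(R,R']$ for some $R'\lesssim R$, and $S<s\lesssim S$. For $s\in\cS$ put
$$b(n,s):=\beta_n\Ind_{(n,s)=1},\qquad\text{and put}\qquad b(n,1):=-\beta_n\sum_{s\in\cS,\ (s,n)=1}\frac1s.$$
Then $|b(n,s)|\le1$ and
\begin{equation}\label{meanzero}
\sum_{s\in\cS\cup\{1\}}\frac{b(n,s)}s=0.
\end{equation}
Since $(a,P)=1$, we have $\cB=\cB_1+\cB_2$, where
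\begin{align*}
\cB_1&:=\sum_{r\in\cR}\sum_{m\le M}\alpha_mA(r,m),\qquad A(r,m):=\sum_{s\in\cS\cup\{1\}}\sum_nb(n,s)\Ind_{mn\equiv a\,(rs)},\\
\cB_2&:=\sum_{s\in\cS}\frac1s\sum_{r\in\cR}\sum_{m,n}\alpha_m\beta_n\Big(\Ind_{(n,s)=1}\Ind_{mn\equiv a\,(r)}-\frac1r\Big).
\end{align*}

All prime factors of $rs$ exceed $Y$. In $\cB_2$ we may therefore replace $1/r$ by $\Ind_{(n,s)=(mn,r)=1}/\phi(r)$, at a cost $\lesssim X/Y$. What remains is a sum over the non-principal characters modulo $r$, whose conductors $r_1$ exceed $Y$. Fix $r_2=r/r_1$ and a dyadic range $r_1\asymp Q$, apply the large sieve, and sum over $r_2$ with weight $1/r_2$. Since $R\ll X^{1/2}/Y$, this gives
$$\cB_2\lesssim\frac XY+\max_{Y\le Q\le R'}\frac{\big((M+Q^2)(N+Q^2)X\big)^{1/2}}Q\lesssim\frac XY+(XM)^{1/2}+X^{1/2}R\lesssim\frac XY.$$

\emph{Step 2: dispersion.} Fix a smooth $w\ge0$, supported in $[-1,2]$, with $w\ge1$ on $[0,1]$. By Cauchy's inequality,
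$$|\cB_1|^2\lesssim RM\,\Sigma,\qquad\Sigma:=\sum_{\substack{R<r\le R'\\(r,a)=1}}\sum_{m\in\Z}w(m/M)|A(r,m)|^2,$$
where $r$ is no longer restricted to $\cR$. As $RM=BX/Z$, it suffices to prove
\begin{equation}\label{goal}
\Sigma\lesssim XZ/Y.
\end{equation}

Expand the square, with variables $n_1,s_1,n_2,s_2$. Consider first the terms $n_1=n_2=n$. Each pair $(m,n)$ with $mn\ne a$ contributes $O(\tau(|mn-a|)^3)$. The pairs with $mn=a$ contribute $\lesssim RS^2\le X$. The total is $\lesssim X\le XZ/Y$.

Now let $n_1\ne n_2$, and put $g:=(s_1,s_2)$ and $Q:=rs_1s_2/g$. We may assume $(n_i,s_i)=1$, since otherwise $b(n_i,s_i)=0$. The two congruences $mn_i\equiv a\pmod{rs_i}$ have a common solution if and only if
\begin{equation}\label{soluble}
(n_1n_2,r)=1\qquad\text{and}\qquad n_1\equiv n_2\pmod{rg}.
\end{equation}
The solutions then form one class $m_0$ modulo $Q$. By Poisson summation, the sum over $m$ equals
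\begin{equation}\label{poisson}
\frac MQ\sum_{\ell\in\Z}\widehat w\Big(\frac{\ell M}Q\Big)\e\Big(\frac{\ell m_0}Q\Big).
\end{equation}

\emph{Step 3: the zero frequency.} The terms $\ell=0$ contribute
$$M\widehat w(0)\sum_r\frac1r\sum_{\substack{n_1\ne n_2,\ n_1\equiv n_2\,(r)\\(n_1n_2,r)=1}}\ \sum_{s_1,s_2}\frac{b(n_1,s_1)\overline{b(n_2,s_2)}}{s_1s_2}\,g\Ind_{n_1\equiv n_2\,(rg)}.$$
By (\ref{meanzero}), we may replace $g\Ind_{n_1\equiv n_2\,(rg)}$ by $g\Ind_{n_1\equiv n_2\,(rg)}-1$. This vanishes if $g=1$. If $g>1$, its absolute value sums to $O(N^2/r)$ over the pairs $n_1\ne n_2$ with $n_1\equiv n_2\pmod r$. Also
$$\sum_{(s_1,s_2)>1}\frac1{s_1s_2}\le\sum_{p>Y}\frac1{p^2}\ll\frac1Y.$$
The contribution is therefore $\ll MN^2/(RY)\ll XZ/Y$.

\emph{Step 4: Kloosterman fractions.} For $\ell\ne0$ we fix $g$, and we separate four cases according to whether $s_i=1$ or $s_i\in\cS$. Put $S_i:=1$ or $S_i:=S$ accordingly. Write $s_i=gs_i'$ and $Q_0:=RS_1S_2/g$, so that
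$$Q=rgs_1's_2',\qquad Q_0\le Q\lesssim Q_0.$$
By the decay of $\widehat w$, we may restrict (\ref{poisson}) to a range $|\ell|\lesssim Q_0/M$ that depends only on $Q_0$.

By (\ref{soluble}), we have $n_1-n_2=jrg$ with $0<|j|\le Z$. The integer $f:=(n_1,n_2)$ is coprime to $rg$, so $f\mid j$. Define $k_1,k_2$ by $m_0n_i=a+rgs_i'k_i$. Then
\begin{equation}\label{det}
n_2s_1'k_1-n_1s_2'k_2=aj,\qquad\frac{m_0}Q=\frac{k_1}{n_1s_2'}+\frac a{n_1Q}.
\end{equation}
Put
$$u:=fn_2s_1',\qquad v:=(n_1/f)s_2'.$$
Since $n_1$ is squarefree and $(n_1,s_1')=(n_2,s_2')=(s_1',s_2')=1$, we have $(u,v)=1$. In particular $(f,v)=1$, so
$$\frac{k_1}{n_1s_2'}=\frac{k_1}{fv}\equiv\frac{k_1\overline f}v+\frac{k_1\overline v}f\pmod1.$$
By (\ref{det}) we have $k_1\overline f\equiv aj\overline u\pmod v$. By the definition of $k_1$ we have $rgs_1'k_1\equiv-a\pmod f$. Hence
\begin{equation}\label{phase}
\e\Big(\frac{\ell m_0}Q\Big)=\e\Big(\frac{\ell aj\,\overline u}v\Big)\,\e\Big(-\frac{\ell a\,\overline{rgs_1'v}}f\Big)\,\e\Big(\frac{\ell a}{n_1Q}\Big).
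\end{equation}

\emph{Step 5: separating the variables.} Fix $\ell$, $j$ and $f$. Fix also the reduced classes of $r$ and $s_1'$ modulo $f$, in at most $f^2$ ways. The middle factor of (\ref{phase}) then depends only on $v$. Three things still link the pair $(n_2,s_1')$ to the pair $(n_1,s_2')$.

The first is the smooth weight. Both $\ell M/Q$ and $\ell a/(n_1Q)$ are $\lesssim1$. So the functions $(Q_0/y)\widehat w(\ell M/y)$ and $\e(\ell a/y)$, and their first three derivatives in $\log y$, are $\lesssim1$ on the ranges of $y=Q$ and $y=n_1Q$ respectively. By Mellin inversion, each can be written there as $\int c(t)y^{\ii t}\de t$, with $\int(1+|t|)|c(t)|\de t\lesssim1$. This leaves a factor $M/Q_0$ and a product of factors of modulus one in the individual variables.

The second is coprimality. Apart from the condition $(n,s)=1$, the coefficient $b(n,s)$ is in each case a function of $n$ times a function of $s$. For squarefree $n_1$, the conditions $(n_1,s_1)=(n_2,s_2)=(s_1',s_2')=1$ and $(n_1,n_2)=f$ together are equivalent to
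$$f\mid n_1,\qquad f\mid n_2,\qquad(n_1n_2,g)=1,\qquad(s_1',f)=1,\qquad(u,v)=1.$$
Only the last of these links the two pairs.

The third is the variable $r=(n_1-n_2)/(jg)$. The condition $(n_1n_2,r)=1$ follows from $(r,f)=1$. So $r$ runs over the integers of $(R,R']$ that lie in a fixed class modulo $f$ and are coprime to $a$, with a weight $r^{\ii t}$. We remove the condition $(r,a)=1$ by M\"obius inversion and the weight by partial summation, at a cost $\lesssim1+|t|$. The remaining constraint says that $n_1-n_2$ lies in a finite arithmetic progression. Its indicator function has the form $\int_0^1\Omega(\theta)\e(\theta n_1)\e(-\theta n_2)\de\theta$, with $\int_0^1|\Omega|\ll L$.

The factor $M/Q_0$ offsets the number of values of $\ell$. We conclude that the frequencies $\ell\ne0$ contribute
\begin{equation}\label{reduced}
\lesssim\sum_g\sum_{0<|j|\le Z}\sum_{f\mid j}f^2\sup_{\ell,x,y}\Big|\sum_{(u,v)=1}x_uy_v\,\e\Big(\frac{\ell aj\,\overline u}v\Big)\Big|.
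\end{equation}
Here $0<|\ell|\lesssim Q_0/M$, $|x_u|\le\tau(u)$ and $|y_v|\le\tau(v)$, and the supports satisfy
$$f^2\mid u,\qquad\frac{fNS_1}g\le u\lesssim\frac{fNS_1}g,\qquad\frac{NS_2}{fg}\le v\lesssim\frac{NS_2}{fg}.$$

\emph{Step 6: conclusion.} Only $|j|\le Z/g$ actually occurs, so
$$|\ell aj|\lesssim\frac{RS_1S_2}{gM}\cdot X\cdot\frac Zg\ll\frac{N^2S_1S_2}{g^2}\le uv.$$
We also have $\|x\|\|y\|\lesssim NS/(fg)$, $uv\lesssim(NS/g)^2$ and $u+v\lesssim fNS/g$. After a dyadic subdivision, Theorem \ref{bc}(a) bounds the inner sum of (\ref{reduced}) by $\lesssim f^{-3/4}(NS/g)^{39/20}$. Now $NS=X^{1/2}Z$, $X^{1/40}=Y^{10}$ and $Z<Y^2$. Thus (\ref{reduced}) is
$$\lesssim Z^{9/4}(X^{1/2}Z)^{39/20}=XZ\cdot\frac{Z^{16/5}}{Y^{10}}\le\frac{XZ}Y.$$
This proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
If $(a,d)>1$, both terms are $\lesssim X^{1/2}$. Suppose that $(a,d)=1$. Since $(d,P)=1$ and $\phi(P)=P(1+O(1/Y))$, the quantity to be bounded is
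$$\sum_{n\le x,\ n\equiv a\,(d)}\Lambda(n)\Gamma(n)+O(X/Y).$$
It therefore suffices to bound $\sum_{n\le x}\Lambda(n)\xi(n)\Gamma(n)$ for each character $\xi$ modulo $d$. We apply Lemma \ref{vaughan} to $\xi\Gamma$.

For $n\ll X$ with $n\ne a$ we have $\Gamma(n)\ll1$, while $\Gamma(a)\lesssim X^{1/2}$. So the terms $n\le X^{1/10}$, and the sums of type II with $\beta$ supported on proper prime powers, are $\lesssim X^{19/20}$. The other sums of type II are covered by Lemma \ref{bilinear}, after absorbing $\xi$ into $\alpha$ and $\beta$.

In a sum of type I, fix $m$ and $P$. If $(m,P)=1$, then splitting $n$ into classes modulo $d$ gives
$$\sum_{n\le x_m}\xi(n)\Big(\Ind_{mn\equiv a\,(P)}-\frac1P\Big)\ll d.$$
If $(m,P)>1$, the congruence has no solution and this sum is $O(X/mP)$. Summing over $m$ and $P$ gives $\lesssim X^{7/10}+X/Y$.
\end{proof}

\section{Proofs of the main results}

We first assemble Theorem \ref{main}. We then deduce Theorems \ref{intervals}, \ref{progressions} and \ref{zeros}, each with $c=\eps/2$, and finally Corollary~\ref{cor}.

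\subsection{The off-diagonal terms}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\nu$ and $\sigma$ from (\ref{def-nu}). Part (i) follows from the construction and Lemma \ref{diagonal}.

For (ii), we use partial summation in $n$. The functions $\Phi(B,\cdot)$ and $\partial_u\Phi(u,\cdot)$ have integral zero and form a bounded set of Schwartz functions. It therefore suffices to show, for such a function $K$ and for $x\le BX$, that
$$\sum_{k\ne0}K(k/h)\sum_{n\le x}\Lambda(n)\nu(n+kq)\ll X.$$
The inner sum is $\sum_d\lambda_d\psi(x;d,-kq)$. For squarefree $d$ we have $\Ind_{(a,d)=1}\,d/\phi(d)=\sum_{r\mid d}\mu(r)c_r(a)/\phi(r)$. With the notation (\ref{def-E}), the left-hand side is therefore
$$x\sum_{k\ne0}K(k/h)\sum_r\widetilde\nu(r)\frac{\mu(r)}{\phi(r)}c_r(kq)+\sum_d\lambda_d\cE(d).$$
The first term is $O(X)$ by Lemma \ref{singular}.

In the second term, the moduli coming from $\Lambda_D-\Lambda_H$ are at most $D$. So are those coming from proper subsets $I$ in (\ref{expand}), since they are $\lesssim X^{1/2}/Y$. These moduli contribute $O(X)$ by Proposition \ref{small}. The others are the $d_0P$ with $d_0\le z$ and $P\in\cP$, and their coefficients do not depend on $P$. The terms $|k|>hX^\eta$ are negligible, and for the other terms $0<|kq|\le X^{1+\eta}$. Proposition \ref{large} gives
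$$\sum_{P\in\cP}\cE(d_0P)-\kappa\cE(d_0)\lesssim hX^{1-1/800}\le X^{1-1/4000}.$$
We sum over $d_0\le z$ and apply Proposition \ref{small} to $\cE(d_0)$. As $\eta$ is small, this proves (ii).

For (iii), the terms $|k|>hX^\eta$ are again negligible. Fix any other $k\ne0$, and put $a:=kq$ and $W_k(u):=\Phi(u,k/h)$. In both cases of (iii), $W_k$ has bounded derivatives, and $W_k(n/X)$ vanishes unless $n\asymp X$ and $n+a\asymp X$. Write $n=d_1m_1$ and $n+a=d_2m_2$. Split $d_1,d_2$ into dyadic ranges and $m_1,m_2$ by a smooth dyadic partition of unity. Then separate the variables in $W_k(d_1m_1/X)$ by Mellin inversion. Theorem \ref{bc}(b) applies to each piece, with $D_i\lesssim X^{1/2}$ and $\Theta=2+|t|$, where $t$ is the Mellin variable. Recombining the main terms, we get
$$\sum_n\nu(n)\nu(n+a)W_k(n/X)-X\int W_k\sum_{(d_1,d_2)\mid a}\frac{\lambda_{d_1}\lambda_{d_2}}{[d_1,d_2]}\lesssim X^{\frac12+\frac7{20}+\frac18}=X^{39/40}.$$
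These errors sum to $\lesssim hX^{39/40}$, which is acceptable. Since $g\Ind_{g\mid a}=\sum_{r\mid g}c_r(a)$, the sum over $d_1,d_2$ equals $\sum_r\widetilde\nu(r)^2c_r(kq)$. We apply Lemma \ref{singular} with $K=\Phi(u,\cdot)$ and integrate over $u$. The main terms then sum to $O(X)$.
\end{proof}

\subsection{The case of primes}

\begin{proof}[Proof of Theorem \ref{intervals}]
Fix real functions $W\in C_c^\infty(1,2)$ and $U\in C_c^\infty(\R)$ with $\int U=0$, and put
$$g(x):=W(x/X)\sum_n\nu(n)U\Big(\frac{n-x}h\Big).$$
We have $V(X,h)\ge2\int(\psi(x+h)-\psi(x)-h)g(x)\de x-\int g^2$. In each integral we replace $W(x/X)$ by $W(n/X)$, where $n=x+O(h)$ is a variable of summation. This costs $h^3X^{o(1)}\ll X$. Since $\int U=0$, we find $h\int g\ll X$, and
\begin{align*}
\int\big(\psi(x+h)-\psi(x)\big)g(x)\de x&=h\sum_{n,k}\Lambda(n)\nu(n+k)W\Big(\frac nX\Big)\int_0^1U\Big(s+\frac kh\Big)\de s+O(X),\\
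\int g(x)^2\de x&=h\sum_{n,k}\nu(n)\nu(n+k)W\Big(\frac nX\Big)^2\int_\R U(s)U\Big(s+\frac kh\Big)\de s+O(X).
\end{align*}
Both weights are kernels, again because $\int U=0$. By Theorem \ref{main}(ii) and (iii) with $q=1$, the terms $k\ne0$ contribute $O(hX)$. For $k=0$ we use (i) and the prime number theorem. This gives
$$V(X,h)\ge\sigma hX\Big(2\int W\int_0^1U-\int W^2\int U^2\Big)+O(hX).$$
Smooth compactly supported functions of integral zero are dense in $L^2(\R)$. We may therefore take $W$ close to $\Ind_{[1,2]}$ and $U$ close to $\Ind_{[0,1]}$ in $L^2$, so that the bracket exceeds $1-\eps/4$. The theorem follows from (\ref{sigma}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{progressions}]
Take $h:=X/q$. Fix a real $W\in C_c^\infty(0,\infty)$ with $\int W=0$, and put
$$g(a):=\sum_{n\equiv a\,(q)}\nu(n)W(n/X).$$
The classes that are not reduced contribute $O(L^4)$ to $\sum_aE(X;q,a)^2$. Hence
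$$V^*(X,q)\ge2\sum_{a\bmod q}E(X;q,a)g(a)-\sum_{a\bmod q}g(a)^2+O(L^4).$$
Since $\sum_mW(m/y)\ll1$ for every $y>0$, we have
$$\frac X{\phi(q)}\sum_{(a,q)=1}g(a)=\frac X{\phi(q)}\sum_{(d,q)=1}\lambda_d\sum_{e\mid q}\mu(e)\sum_mW\Big(\frac{dem}X\Big)\ll hX^{2/3+o(1)}\ll X.$$
The remaining sums are
\begin{align*}
\sum_a\psi(X;q,a)g(a)&=\sum_k\sum_{n\le X}\Lambda(n)\nu(n+kq)W\Big(\frac nX+\frac kh\Big),\\
\sum_ag(a)^2&=\sum_k\sum_n\nu(n)\nu(n+kq)W\Big(\frac nX\Big)W\Big(\frac nX+\frac kh\Big).
\end{align*}
Theorem \ref{main} applies to both, with $B=1$ in the first. We obtain
$$V^*(X,q)\ge\sigma X\Big(2\int_0^1W-\int W^2\Big)+O(X).$$
Take $W$ close to $\Ind_{[0,1]}$ in $L^2(0,\infty)$, so that the bracket exceeds $1-\eps/4$. As $X/h^3=q^3/X^2$, the theorem follows from (\ref{sigma}).
\end{proof}

\subsection{The case of zeros}

\begin{proof}[Proof of Theorem \ref{zeros}]
Put $X:=T^\alpha$ and $h:=X/T$, so that $1\le h\le X^{1/1000}$. With $m(u):=\min(u,1/u)$, let
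$$\mathcal Z(t):=-2\sum_\gamma\frac{X^{\ii(\gamma-t)}}{1+(t-\gamma)^2},\qquad A(t):=\sum_n\frac{\Lambda(n)m(n/X)}{n^{1/2+\ii t}}.$$
On RH, Montgomery \cite{montgomery} showed that
$$F(\alpha)\,T\log T=\int_0^T|\mathcal Z(t)|^2\de t+O(\log^3T),\qquad\mathcal Z(t)=A(t)+O\Big(\frac{X^{1/2}}{1+t^2}+\frac{\log(|t|+2)}X\Big).$$
In particular $\mathcal Z(t)=A(t)+O(1)$ for $t\asymp T$. This is our only use of RH.

Fix $\Psi\in C_c^\infty(0,1)$ with $0\le\Psi\le1$. Fix a real $W\in C_c^\infty(0,\infty)$ that vanishes near $1$, so that $mW$ is smooth. Put
$$G(t):=\sum_n\frac{\nu(n)W(n/X)}{n^{1/2+\ii t}}.$$
Integrating term by term, we get
$$\int A(t)\overline{G(t)}\Psi\Big(\frac tT\Big)\de t=T\sum_{n,k}\frac{\Lambda(n)\nu(n+k)}{\sqrt{n(n+k)}}\,m\Big(\frac nX\Big)W\Big(\frac{n+k}X\Big)\widehat\Psi\Big(\frac T{2\pi}\log\frac n{n+k}\Big).$$
The terms $|k|>hX^\eta$ are negligible. In the others, we replace $n+k$ by $n$ in $W$ and in the square root, and we replace the logarithm by $-k/n$. The total cost is $\lesssim h$. The right-hand side becomes
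$$\frac TX\sum_{n,k}\Lambda(n)\nu(n+k)\Phi\Big(\frac nX,\frac kh\Big)+O(T),\qquad\Phi(u,y):=\frac{m(u)W(u)}u\,\widehat\Psi\Big(-\frac y{2\pi u}\Big).$$
This $\Phi$ is a kernel, because $\int\widehat\Psi=\Psi(0)=0$. The same computation applies to $|G|^2$, with $\nu$ and $W$ in place of $\Lambda$ and $m$. Theorem \ref{main} now gives
\begin{align*}
\int A(t)\overline{G(t)}\Psi(t/T)\de t&=\sigma T\widehat\Psi(0)\int m(u)W(u)\frac{\de u}u+O(T),\\
\int|G(t)|^2\Psi(t/T)\de t&\le\sigma T\widehat\Psi(0)\int W(u)^2\frac{\de u}u+O(T).
\end{align*}
By the second estimate and Cauchy's inequality, replacing $A$ by $\mathcal Z$ in the first costs $O(TL^{1/2})$. We have $|\mathcal Z|^2\ge2\operatorname{Re}\mathcal Z\overline G-|G|^2$ and $\int_0^\infty m(u)^2\de u/u=1$. Hence
$$\int_0^T|\mathcal Z(t)|^2\de t\ge\sigma T\,\widehat\Psi(0)\Big(1-\int_0^\infty\big(W(u)-m(u)\big)^2\frac{\de u}u\Big)+O(TL^{1/2}).$$
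Choose $\Psi$ and $W$ so that the coefficient of $\sigma T$ exceeds $1-\eps/4$. Since $\frac12\log(X/h^3)=(\frac32-\alpha)\log T$ and $L\ge\log T$, the theorem follows from (\ref{sigma}).
\end{proof}

\subsection{Proof of the corollary}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\delta:=\min(c/4,10^{-3})$. For $h\le X^\delta$, we have
$$\frac12\log\frac X{h^3}+cL\ge\Big(\frac12-\frac{3\delta}2+4\delta\Big)L\ge\Big(\frac12+\delta\Big)L.$$
The first two claims follow from Theorem \ref{intervals}, and from Theorem \ref{progressions} with $h=X/q$. For $1\le\alpha\le1+\delta$, Theorem \ref{zeros} gives $F(\alpha)\ge\frac12-\delta+c\ge\frac12+\delta$.
\end{proof}

\end{document}
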